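# Gap Hamming distance is hard for Arthur–Merlin protocols

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Arthur–Merlin communication complexity of the gap Hamming distance problem on $n$ bits lies between $\Omega(\sqrt n/\log n)$ and $O(\sqrt n)$. More generally, for every fixed $d$, the optimal cost of a randomized protocol with $d$ alternating quantifiers is $n^{1/(2d)}$, up to a factor $(\log n)^{1/d}$. We also show that an Arthur–Merlin streaming algorithm which approximates the number of distinct elements within $1\pm\varepsilon$, using a $w$-bit proof and $s$ bits of space, needs $(w+1)^2s=\Omega(1/(\varepsilon\log(1/\varepsilon))^2)$. The lower bounds follow from a new inequality for the supports of low-rank matrices. They all depend on one deep cited result, the flat theorem for the asymptotic spectrum of tensors, which appears in a recent preprint.

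## 1 Introduction

Babai, Frankl, and Simon [BFS86] introduced communication analogues of the classical complexity classes forty years ago. Nondeterministic and randomized protocols are by now well understood, but their combination is not.

In an *Arthur–Merlin* protocol, Alice and Bob toss public coins. A prover who sees the coins and both inputs then tries to convince them to accept. Lower bounds in this model are a prerequisite for lower bounds on the communication polynomial hierarchy and on several kinds of streaming proof systems. To our knowledge, the best published bound for an explicit function is logarithmic.

A natural test case is *gap Hamming distance*. Here the players must decide whether two $n$-bit strings are at distance at most $n/2-\sqrt n$ or at least $n/2+\sqrt n$. Indyk and Woodruff [IW03] introduced the problem to study approximate counting in data streams. Its randomized complexity is $\Theta(n)$ [CR12]. When the prover speaks before the coins are tossed, Gur and Raz [GR15] proved a bound of $\Omega(\sqrt n)$. Their streaming model, however, lets the prover see a random string first, and their bound does not cover this case.

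The obstacle is that the usual methods study one rectangle at a time. Once the coins are fixed, an Arthur–Merlin protocol is a union of rectangles. Its soundness constrains only the union, so each individual rectangle may look harmless.

We determine the Arthur–Merlin complexity of gap Hamming distance up to a logarithmic factor: it is $\tilde\Theta(\sqrt n)$. The main step is an inequality about the union as a whole. Suppose that the set of nonzero entries of a rank-$r$ matrix distinguishes independent strings from strings with correlation $\Theta(\theta)$, with constant advantage. We show that then
$$\log r=\Omega\left(\frac1{\theta\log(1/\theta)}\right).$$

### 1.1 Related work

Klauck [Kla03] proved lower bounds for Merlin–Arthur protocols, and Aaronson and Wigderson [AW09] gave nearly matching protocols. Göös, Pitassi, and Watson [GPW16] proved lower bounds for unambiguous Arthur–Merlin protocols.

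Razborov [Raz89] showed that sufficiently rigid matrices lie outside the communication polynomial hierarchy (see also [Wun12]). Matrices of this kind have been constructed with an NP oracle [AC19, BHPT20], but these constructions give no bound for a natural problem such as ours.

The closest work in technique is the flat theorem of an OpenAI preprint [OAI26], together with its applications to linear circuits and depth-two circuits, described and extended by Tomar [Tom26]. From this line of work we take the idea of placing copies of the row and column labels of a matrix at points in the plane and comparing the resulting tensor with a swap. Tomar obtains rigidity $(N^2/r)2^{\Omega(\sqrt{\log r})}$ for explicit $N\times N$ matrices at rank $r$. This tolerates errors on a fraction of the entries not much larger than $1/r$, whereas a protocol errs on a constant fraction.

For polynomials in place of low-rank matrices, the analogue of our inequality is the degree lower bound for the coin problem [LSSTV21].

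### 1.2 Overview of techniques

The flat theorem assigns a *price* to every tensor whose parties are points in the plane. Sending a bit costs the distance travelled, local linear maps are free, and a sum of a few tensors costs little more than its most expensive term.

Our proof has two parts. Let $A$ and $B$ be nearby points, and let $O$ be at distance about one from both. Consider the tensor in which $A$ holds $x$, $B$ holds $y$, and $O$ holds both, restricted to pairs with correlation $\Omega(\theta)$.

The first part shows that if $|AB|$ is about $\theta\log(1/\theta)$, then the correlation buys nothing: the tensor costs as much as sending $x$ and $y$ in full. To prove this, we write the swap operator as a low-rank operator plus six operators supported on correlated pairs. The decomposition adapts the interpolation argument by which Alman and Williams [AW17] showed that the Hadamard matrix is not rigid.

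The second part shows that a low-rank matrix which detects correlation does buy something. The parties $A$ and $B$ apply the matrix between them, which is cheap because they are close. This removes most candidates for $x$ given $y$. As in Slepian–Wolf coding [SW73], it is then enough to send a hash of $x$ to $O$. The party $O$ can undo the values of the nonzero entries, so only the support matters. Comparing the two parts gives the inequality.

### 1.3 Consequences for alternation and streaming

A protocol with $d$ quantifiers and cost $c$ can be approximated by a matrix of rank $2^{O(c^d)}$. Our inequality is sharp enough that this step loses almost nothing, and we obtain matching bounds for every $d$.

The inequality also covers matrices in which Alice sends Bob a message in addition to the low-rank part. The message can be routed along a slight detour, at a cost quadratic in the size of the detour. This gives a trade-off for streaming algorithms that is stronger than the one implied by rank alone. Both applications appear in Section 6.

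## 2 Preliminaries and notation

Logarithms are to base two, and $\operatorname{dist}$ denotes Hamming distance. The partial function $\mathrm{GHD}_n$ equals $1$ if $\operatorname{dist}(x,y)\le n/2-\sqrt n$ and $0$ if $\operatorname{dist}(x,y)\ge n/2+\sqrt n$.

A $\Sigma_d$ protocol of cost $c$ is a family of rectangles $\mathcal R_z$, indexed by tuples $z=(z_1,\dots,z_d)$ of strings of total length $c$. It accepts $(x,y)$ when
$$\exists z_1\,\forall z_2\,\exists z_3\cdots\quad (x,y)\in\mathcal R_z\ \ (d\text{ odd}),\qquad (x,y)\notin\mathcal R_z\ \ (d\text{ even}).$$
We write $\mathrm{BP}\Sigma_d(f)$ for the least $c$ such that some distribution over $\Sigma_d$ protocols of cost $c$ is correct with probability at least $2/3$ on every input in the domain of $f$. Arthur–Merlin complexity is $\mathrm{AM}(f)=\mathrm{BP}\Sigma_1(f)$.

The distribution $\mu_\theta$ on $\{0,1\}^b\times\{0,1\}^b$ takes $x$ uniform and sets $y_i=x_i$ with probability $1/2+\theta$, independently for each $i$. Thus $\mu_0$ is uniform. The support $\operatorname{supp}M$ of a matrix is the set of positions of its nonzero entries.

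We let $\mathrm{KL}(a\|a_0)$ be the relative entropy between coins of biases $a$ and $a_0$. We use Pinsker's inequality $\mathrm{KL}(a\|a_0)\ge 2(a-a_0)^2$ and the Chernoff bound
$$\Pr[\mathrm{Bin}(m,a_0)\ge am]\le 2^{-m\,\mathrm{KL}(a\|a_0)}\qquad(a>a_0).$$

**Definition 1 (Factorization).** An *$(r,s)$-factorization* of a matrix $M$ is an expression
$$M(x,y)=\sum_{t=1}^r\alpha_t(x)\,\beta_t(\psi_t(x),y),$$
where $\alpha_t,\beta_t$ are scalar functions and each $\psi_t$ takes values in $\{0,1\}^s$.

A matrix has an $(r,0)$-factorization exactly when its rank is at most $r$.

## 3 The method

Throughout Sections 3 and 4 we work over an algebraically closed field of characteristic other than two.

### 3.1 Prices of tensors

Fix a finite set of points in the Euclidean plane, called *parties*. A tensor is an element of $\bigotimes_pV_p$, with one finite-dimensional space for each party. Parties that are not mentioned have dimension one.

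We write $T'\le T$ if $T'$ is obtained from $T$ by applying a linear map at each party. The product $T\otimes T'$ is taken party by party. The *wire* of dimension $R$ between $p$ and $q$ is
$$W_{pq}(R)=\sum_{i=1}^R|i\rangle_p|i\rangle_q .$$

Several operations are local linear maps. A party may copy, relabel, or erase a basis label, and may multiply by any function of the labels it holds. It may also *send* an $R$-dimensional register to another party by contracting it with its end of a wire of dimension $R$.

The following theorem asserts the existence of certain points of Strassen's asymptotic spectrum [Str88]. We use it as a black box. It is the planar case of [OAI26, Theorem 1.2], which we quote as recorded by Tomar [Tom26, Hypothesis F and Section 1.4].

**Theorem 2 (Flat theorem).** Over every field, and for every finite set of parties in the plane, there are a constant $\kappa>0$ and a function $\Phi$ from tensors to nonnegative reals with the following properties.

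1. If $T'\le T$, then $\Phi(T')\le\Phi(T)$.
2. $\Phi(T\otimes T')=\Phi(T)\Phi(T')$ and $\Phi(T\oplus T')=\Phi(T)+\Phi(T')$.
3. $\kappa\log\Phi(W_{pq}(2))=|pq|$ for all distinct parties $p,q$, where $|pq|$ is their Euclidean distance.

We call $\operatorname{pr}(T)=\kappa\log\Phi(T)$ the *price* of $T$.

**Fact 3.** The price is monotone under $\le$ and additive under $\otimes$. Moreover,
$$\operatorname{pr}(W_{pq}(R))=|pq|\log R,\qquad \operatorname{pr}\Big(\sum_{i=1}^tT_i\Big)\le\max_i\operatorname{pr}(T_i)+\kappa\log t .$$

For the first formula, compare large powers of $R$ with powers of two. For the second, note that $\sum_iT_i\le\bigoplus_iT_i$.

### 3.2 The configuration

Fix $0<\theta\le1/10$, $0<\lambda\le1/4$, and $0<h\le1/10$. Put
$$\varphi=3\theta\log(e/\theta),\qquad \ell=\sqrt{1+\varphi^2}.$$
Then $\varphi<3/2$ and $\ell<2$. We use seven parties:
$$O=(0,0),\quad A=(1,\varphi),\quad B=(1,-\varphi),\quad C=(0,h),\quad D=(0,-h),$$
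$$P=(1-2\lambda)A,\qquad Q=(1-\lambda)B .$$
Thus $P$ lies on the segment $AO$ and $Q$ lies on the segment $BO$. Both segments have length $\ell$, and $1/2\le|PO|\le2$.

Fix a price for this configuration. All of these choices stay fixed while a length parameter $N$ grows. Let
$$E=\{(x,y)\in\{0,1\}^N\times\{0,1\}^N:\operatorname{dist}(x,y)\le(1/2-\theta)N\},$$
and define
$$T_E=\sum_{(x,y)\in E}|x\rangle_A|y\rangle_B|x,y\rangle_O .$$

### 3.3 Correlated pairs cannot be compressed

Sending $x$ and $y$ to $O$ produces $T_E$ at price $2\ell N$. When $h$ is small, this is essentially optimal.

**Theorem 4.** For all sufficiently large $N$,
$$\operatorname{pr}(T_E)\ge2\ell N-2hN-3\kappa .$$

**Proof.** We decompose a tensor of known price into seven terms. One is too cheap to account for that price, and the other six can be made from $T_E$.

Let $V$ be the space with basis $\{0,1\}^N$. For an operator $U$ on $V\otimes V$, define
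$$[U]=\sum_{x,y}|x\rangle_A|y\rangle_B\otimes\big(U|x,y\rangle\big)_{CD}.$$
The swap operator gives $[\mathrm{SWAP}]=W_{AD}(2^N)\otimes W_{BC}(2^N)$, which has price $2N|AD|$.

*The Bell basis.* Let $X,Y,Z$ be the Pauli matrices. At a single position, the operators $X\otimes X$, $Y\otimes Y$, $Z\otimes Z$ have the following common eigenvectors and eigenvalues.

| vector | $X\otimes X$ | $Y\otimes Y$ | $Z\otimes Z$ |
|---|---|---|---|
| $\lvert00\rangle+\lvert11\rangle$ | $+1$ | $-1$ | $+1$ |
| $\lvert00\rangle-\lvert11\rangle$ | $-1$ | $+1$ | $+1$ |
| $\lvert01\rangle+\lvert10\rangle$ | $+1$ | $+1$ | $-1$ |
| $\lvert01\rangle-\lvert10\rangle$ | $-1$ | $-1$ | $-1$ |

The last vector is the *singlet*. The projection onto it is
$$\Lambda=(I-X\otimes X-Y\otimes Y-Z\otimes Z)/4 .$$
Products of these vectors over the $N$ positions form a basis of $V\otimes V$.

For a basis vector $v$, let $q(v)$ be its number of singlets. For $\sigma\in\{X,Y,Z\}$, let $d_\sigma(v)$ be the number of positions at which $\sigma\otimes\sigma$ has eigenvalue $-1$. Then
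$$\mathrm{SWAP}\,v=(-1)^{q(v)}v,\qquad d_X(v)+d_Y(v)+d_Z(v)=N+2q(v).$$

Call $v$ *typical* if $|d_\sigma(v)-N/2|<\theta N$ for all three $\sigma$. A typical $v$ has $|q(v)-N/4|<3\theta N/2$. Hence $q(v)\in\{q_0,\dots,q_0+\Delta\}$ for a fixed integer $q_0$, where $\Delta=\lfloor3\theta N\rfloor$.

*The low-rank term.* By the binomial theorem, the integer-valued polynomial
$$p(q)=(-1)^{q_0}\sum_{j=0}^{\Delta}(-2)^j\binom{q-q_0}{j}$$
equals $(-1)^q$ on this range. Let $L$ be the operator with $Lv=p(q(v))v$.

The polynomial $p$ is an integer combination of the $\binom qj$ with $j\le\Delta$. The operator $\sum_{|J|=j}\prod_{i\in J}\Lambda_i$ acts on $v$ as $\binom{q(v)}j$. It follows that $L=\sum_\tau c_\tau\,\tau\otimes\tau$, where $\tau$ ranges over Pauli strings with at most $\Delta$ factors other than the identity. The number of these strings is
$$\sum_{j\le\Delta}\binom Nj3^j\le\theta^{-\Delta}(1+3\theta)^N\le(e/\theta)^{3\theta N}=2^{\varphi N}.$$

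To produce $[L]$, send $x$ from $A$ to $C$, send $y$ from $B$ to $D$, and share $\tau$ through a wire between $C$ and $D$. Therefore
$$\operatorname{pr}([L])\le2N|AC|+2h\varphi N .$$
Since $|AC|\le|AD|<1.9$, we have
$$|AD|-|AC|=\frac{4\varphi h}{|AD|+|AC|}\ge\frac{20}{19}\varphi h .$$
For large $N$ this gives
$$\operatorname{pr}([L])<\operatorname{pr}([\mathrm{SWAP}])-3\kappa.\tag{1}$$

*The other six terms.* Let $\Pi_1,\dots,\Pi_6$ be the projections, diagonal in the Bell basis, defined by the six conditions
$$d_\sigma\le(1/2-\theta)N,\qquad d_\sigma\ge(1/2+\theta)N\qquad(\sigma=X,Y,Z).$$
The operator $\mathrm{SWAP}-L$ is diagonal in this basis and vanishes on typical vectors. Assigning each remaining vector to one condition that it satisfies, we obtain
$$\mathrm{SWAP}=L+\sum_{i=1}^6U_i\Pi_i\tag{2}$$
for suitable operators $U_i$.

The condition $d_Z\le(1/2-\theta)N$ defines the projection $\Pi_E$ onto the span of the $|x,y\rangle$ with $(x,y)\in E$. The matrices $X,Y,Z$ are conjugate, and complementing $y$ exchanges the two conditions on $d_Z$. Thus each $\Pi_i$ has the form $\Gamma\Pi_E\Gamma^{-1}$, with $\Gamma=\Gamma_1\otimes\Gamma_2$ and $\Gamma_1,\Gamma_2$ invertible on $V$.

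We can now make $[U_i\Pi_i]$ from $T_E$. The parties $A$ and $B$ apply the transposes of $\Gamma_1^{-1}$ and $\Gamma_2^{-1}$. The party $O$ applies $U_i\Gamma$ and sends the two halves of the result to $C$ and $D$. Hence
$$\operatorname{pr}([U_i\Pi_i])\le\operatorname{pr}(T_E)+2hN .$$

By (2) and Fact 3, one of the seven terms has price at least $2N|AD|-3\kappa$. By (1), that term is not $[L]$. As $|AD|\ge\ell$, the theorem follows. $\square$

## 4 Techniques to bound $\operatorname{pr}(T_E)$

We now give a way to produce $T_E$ more cheaply from matrices with suitable supports. For a matrix $G$ indexed by $\{0,1\}^N\times\{0,1\}^N$, define its *filter* to be
$$F_G=\sum_{x,y}G(x,y)\,|x\rangle_A|x\rangle_P|y\rangle_B|y\rangle_Q .$$
It will be convenient to put
$$\omega(R,S)=\frac{4\varphi^2}{\lambda}\,S+(5\lambda+2\varphi)\log R .$$

**Lemma 5.** If $G$ has an $(R,S)$-factorization, then
$$\operatorname{pr}(F_G)\le N(|AP|+|BQ|)+\omega(R,S)+7 .$$

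**Proof.** We treat the message $\psi_t(x)$ as part of the description of $x$, and route only that part through $Q$.

We may assume $S\le N$, since otherwise we can take $\psi_t(x)=x$. For each $t$, cut the fibers of $\psi_t$ into cells of size at most $2^{N-S}$. At most $2^S+2^S$ cells are needed. Given $t$, a string $x$ is then specified by its cell $u\in\{0,1\}^{S+1}$ and its position $v\in\{0,1\}^{N-S}$ in the cell. The pair $(t,u)$ determines $\psi_t(x)$.

The construction has four steps.

1. $B$ prepares $\sum_y|y\rangle$ and sends a copy of $y$ to $Q$.
2. $A$ prepares $\sum_{x,t}\alpha_t(x)|x,t\rangle$. It sends $(t,u)$ to $Q$ and $(t,v)$ to $P$, and keeps only $x$.
3. $Q$ multiplies by $\beta_t(\psi_t(x),y)$, erases $t$, and sends $u$ on to $P$.
4. $P$ replaces $(t,u,v)$ by $x$.

No party holds $t$ at the end, so the terms for different $t$ add up to $F_G$. The total price of the wires is
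$$N|BQ|+(N-S)|AP|+(S+1)(|AQ|+|QP|)+(|AP|+|AQ|)\log R .$$
Both $|AQ|$ and $|QP|$ are at most $\sqrt{\lambda^2+4\varphi^2}$. This quantity is at most each of $\lambda+2\varphi^2/\lambda$, $\lambda+2\varphi$, and $7/2$. Together with $2\lambda\le|AP|\le4\lambda$, these bounds give the lemma. $\square$

**Lemma 6.** Let $k\ge0$ and $0<\gamma\le1$. Let $G$ be a random matrix such that:

1. each $(x,y)\in E$ lies in $\operatorname{supp}G$ with probability at least $\gamma$;
2. for each $y$, the expected number of nonzero entries in column $y$ is at most $2^{N-k}$;
3. $G$ always has an $(R,S)$-factorization.

Then
$$\operatorname{pr}(T_E)\le2\ell N-k/2+\omega(R,S)+O(\log(2N/\gamma)),$$
where the implied constant depends only on $\kappa$.

**Proof.** Put $H=\lceil2^{N-k+1}/\gamma\rceil$. The first two assumptions imply $2^{N-k}\ge\gamma$, so
$$\log H\le N-k+2+\log(1/\gamma).$$

Independently of $G$, choose a uniformly random function $g:\{0,1\}^N\to\{1,\dots,H\}$. Say that $(G,g)$ *isolates* $(x,y)$ if $G(x,y)\ne0$ and no $x'\ne x$ has both $G(x',y)\ne0$ and $g(x')=g(x)$.

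Each pair in $E$ is isolated with probability at least $\gamma-2^{N-k}/H\ge\gamma/2$. Take $t=\lceil4N/\gamma\rceil$ independent samples $(G_j,g_j)$. A given pair is isolated by none of them with probability at most $e^{-2N}<4^{-N}$. We may therefore fix the samples and a partition $E=E_1\cup\dots\cup E_t$ such that $(G_j,g_j)$ isolates every pair in $E_j$.

Start with $F_{G_j}$. Let $P$ replace $x$ by $g_j(x)$ and send it to $O$, and let $Q$ send $y$ to $O$. This produces
$$\sum_{x,y}G_j(x,y)\,|x\rangle_A|y\rangle_B|g_j(x),y\rangle_O .$$
For each $(x,y)\in E_j$, the party $O$ maps $|g_j(x),y\rangle$ to $G_j(x,y)^{-1}|x,y\rangle$. It maps all other basis vectors to zero. By isolation, this map is well defined and the result is exactly
$$\sum_{(x,y)\in E_j}|x\rangle_A|y\rangle_B|x,y\rangle_O .$$

Summing over $j$ gives $T_E$. Lemma 5 and Fact 3 now yield
$$\operatorname{pr}(T_E)\le N(|AP|+|BQ|+|QO|)+|PO|\log H+\omega(R,S)+7+\kappa\log t .$$
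To finish, use $|AP|+|PO|=|BQ|+|QO|=\ell$ and $1/2\le|PO|\le2$. $\square$

## 5 Lower bounds for matrices that detect correlation

We can now prove the main inequality. It does not depend on the length $b$ of the strings.

**Theorem 7.** Let $0<\theta\le1/10$ and $\varphi=3\theta\log(e/\theta)$. Let $M$ be a matrix indexed by $\{0,1\}^b\times\{0,1\}^b$, over a field of characteristic other than two, with an $(r,s)$-factorization. Put
$$a=\mu_\theta(\operatorname{supp}M),\qquad a_0=\mu_0(\operatorname{supp}M),$$
and suppose that $a>a_0$. Then for every $0<\lambda\le1/4$,
$$\mathrm{KL}(a\|a_0)\le\frac{8\varphi^2s}{\lambda}+(10\lambda+4\varphi)\log(r+1).$$
In particular, if $M$ has rank $r$, then
$$\mathrm{KL}(a\|a_0)\le12\,\theta\log(e/\theta)\log(r+1).$$

**Proof.** We apply $M$ to many blocks and test whether the fraction of nonzero values is close to $a$ or larger. Pairs in $E$ pass this test with noticeable probability, while independent pairs rarely do.

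Pass to the algebraic closure of the field. Fix $a'$ with $a_0<a'<a$, fix $0<h\le1/10$, and take a price for the configuration of Section 3.2. Let $N=bm$, and split strings of length $N$ into $m$ blocks of length $b$. Define
$$G_0(x,y)=\sum_{J\subseteq\{1,\dots,m\},\ |J|\ge a'm}c_J\prod_{j\in J}M(x_j,y_j).$$
The field is infinite, so we can choose the $c_J$ such that an entry vanishes only when all of its products vanish. The support of $G_0$ then consists of the pairs with at least $a'm$ blocks in $\operatorname{supp}M$. Expanding the products gives $\sum_Jr^{|J|}\le(r+1)^m$ terms, so $G_0$ has an $((r+1)^m,sm)$-factorization.

We randomize $G_0$ using the following choices:

- a uniformly random integer $v\in[0,(1/2-\theta)N]$;
- a uniformly random permutation $\sigma$ of the $N$ coordinates;
- a uniformly random string $u\in\{0,1\}^N$;
- a string $\xi\in\{0,1\}^N$ whose bits, given $v$, are independently $1$ with probability
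$$\nu=\frac{1/2-\theta-v/N}{1-2v/N}.$$

Set
$$G(x,y)=G_0(\sigma x\oplus u,\ \sigma y\oplus u\oplus\xi).$$
This only permutes the rows and columns of $G_0$, so the factorization is preserved.

*Pairs in $E$.* Fix $(x,y)\in E$. With probability at least $1/N$ we have $v=\operatorname{dist}(x,y)$. Condition on this event.

A block of $\sigma(x\oplus y)$ is a sample of $b$ bits without replacement. It is within statistical distance $b^2/N$ of $b$ independent bits of bias $v/N$. Adding $\xi$ changes this bias to exactly $1/2-\theta$. Since $u$ is uniform, each block of the transformed pair is within distance $b^2/N$ of $\mu_\theta$.

The expected fraction of blocks in $\operatorname{supp}M$ is therefore at least $a-b^2/N$. As this fraction is at most one, it reaches $a'$ with probability at least $a-a'-b^2/N$. For large $N$, the first assumption of Lemma 6 thus holds with $\gamma=(a-a')/(2N)$.

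*Columns.* Fix $y$. When $x$ and $u$ are uniform, the transformed pair is uniform. By the Chernoff bound, the second assumption of Lemma 6 holds with $k=m\,\mathrm{KL}(a'\|a_0)$.

*Comparison.* Theorem 4 and Lemma 6 together give
$$2\ell N-2hN-3\kappa\le2\ell N-\frac m2\,\mathrm{KL}(a'\|a_0)+m\,\omega(r+1,s)+O(\log N).$$
Dividing by $m$ and letting $m\to\infty$, we obtain
$$\tfrac12\mathrm{KL}(a'\|a_0)\le\omega(r+1,s)+2hb .$$
This inequality no longer involves the price, and it holds for every small $h$. Let $h\to0$ and $a'\to a$ to get the first claim. For the second, take $s=0$ and let $\lambda\to0$. $\square$

## 6 Applications

We first pass from the promise problem to the distributions in Theorem 7. In this section $n\ge4900$, $\theta=7/\sqrt n$, and
$$\varphi=3\theta\log(e/\theta)=\Theta(\log n/\sqrt n).$$

**Lemma 8.** Let $M$ be a random matrix over a field of characteristic other than two which always has an $(r,s)$-factorization. Suppose that each $1$-input of $\mathrm{GHD}_n$ lies in $\operatorname{supp}M$ with probability at least $0.64$, and each $0$-input with probability at most $0.36$. Then for every $0<\lambda\le1/4$,
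$$\frac18\le\frac{8\varphi^2s}{\lambda}+(10\lambda+4\varphi)\log(r+1).$$

**Proof.** Let $j=\lceil6\sqrt n\rceil$ and $b=n-j$. Pad a pair of $b$-bit strings with $j$ coordinates on which they disagree.

By Hoeffding's inequality, each of the following holds except with probability $e^{-8}$. Under $\mu_0$, the padded pair has distance at least
$$n/2+j/2-2\sqrt n\ge n/2+\sqrt n .$$
Under $\mu_\theta$, it has distance at most
$$n/2+j/2-\theta b+2\sqrt n\le n/2-2\sqrt n+44\le n/2-\sqrt n .$$

By averaging, some outcome of $M$, restricted to the padded pairs, has $a-a_0\ge1/4$. Now apply Theorem 7 and Pinsker's inequality. $\square$

### 6.1 Arthur–Merlin and alternating protocols

**Theorem 9.** For every fixed $d\ge1$,
$$\Omega\left(\Big(\frac{\sqrt n}{\log n}\Big)^{1/d}\right)\le\mathrm{BP}\Sigma_d(\mathrm{GHD}_n)\le O\big(n^{1/(2d)}\big).$$
In particular, $\mathrm{AM}(\mathrm{GHD}_n)$ lies between $\Omega(\sqrt n/\log n)$ and $O(\sqrt n)$.

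**Proof.** *Lower bound.* We use the approximation method of Razborov and Smolensky [Raz87, Smo87], as in [Raz89].

A $\Sigma_d$ protocol of cost $c\ge1$ is a depth-$d$ formula with at most $d2^c$ gates. Its inputs are the indicators of $2^c$ rectangles, or their negations. Over $\mathbb F_3$, an OR of bits $v_i$ equals
$$1-\prod_{j=1}^{k}\Big(1-\big(\textstyle\sum_ia_{ji}v_i\big)^2\Big)$$
except with probability $3^{-k}$ over uniformly random coefficients $a_{ji}$. An AND is handled by complementation.

Replace the top gate using $k=O(1)$, and every other gate using $k=O(c)$. We obtain a random polynomial of degree $O(c^{d-1})$ in the rectangle indicators. On each input it agrees with the protocol with probability at least $0.98$.

Each monomial is a matrix of rank at most one, so the polynomial is a matrix of rank $2^{O(c^d)}$. Choosing the protocol at random as well, we meet the assumptions of Lemma 8 with $s=0$. Letting $\lambda\to0$ gives $c^d=\Omega(1/\varphi)$.

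*Upper bound.* This adapts the formulas for approximate majority of O'Donnell and Wimmer [OW07] and Amano [Ama09]. Let $\delta=1/\sqrt n$ and $t=\lceil8\delta^{-1/d}\rceil$.

Call a random event a *$(u,\gamma)$-test* if it has probability at least $u$ on all inputs of one value of $\mathrm{GHD}_n$, and at most $(1-\gamma)u$ on all inputs of the other value. We say that it *favors* the first value. We maintain $e^{-4t}\le u\le e^{-t/2}$ and $\gamma\le1/2$.

At level one, sample $t$ coordinates with replacement and consider the event that $x$ and $y$ agree on all of them. It has probability at least $u=2^{-t}$ on $1$-inputs and at most $ue^{-2\delta t}$ on $0$-inputs. So it is a test with $\gamma=\min(1/2,\delta t)$. Asking for disagreement on all the sampled coordinates instead gives a test that favors $0$.

Given a $(u,\gamma)$-test, take $W=\lceil t/u\rceil$ independent copies. The test at the next level is the event that none of them occurs.

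- On inputs of the value that was not favored, its probability is at least $u'=(1-(1-\gamma)u)^W$. This lies between $e^{-4t}$ and $e^{-t/2}$.
- On inputs of the favored value, its probability is at most $(1-u)^W\le u'e^{-\gamma t}$.

The new event is thus a $(u',\min(1/2,\gamma t/2))$-test, and it favors the opposite value.

Choose the level-one test so that the level-$d$ test favors $1$. By the choice of $t$, the level-$d$ test has probability at least some $u$ on $1$-inputs and at most $e^{-3}u$ on $0$-inputs. Accept if at least one of $\lceil2/u\rceil$ independent copies occurs. The error is at most $\max(e^{-2},3e^{-3})<1/3$.

This acceptance condition has $d$ alternating quantifiers, beginning with $\exists$, each over $2^{O(t)}$ choices. A level-one event is a union of at most $2^t$ rectangles, and this union merges with the innermost quantifier. The cost is $O(t)$. $\square$

**Remark 10.** Complementing $y$ negates $\mathrm{GHD}_n$, so the same bounds hold for protocols that begin with a universal quantifier. The lower bound also applies to every total function extending $\mathrm{GHD}_n$, such as the predicate $\operatorname{dist}(x,y)\le n/2$.

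### 6.2 Streaming with a prover

A *$(w,s)$-protocol* proceeds as follows. A public random string is drawn. Merlin, who sees this string and both inputs, announces a proof of $w$ bits. Alice then sends $s\ge1$ bits to Bob, who accepts or rejects. Alice and Bob may use private coins.

The *value* of an input is its acceptance probability under Merlin's best strategy. It must be at least $2/3$ on $1$-inputs and at most $1/3$ on $0$-inputs.

**Theorem 11.** Every $(w,s)$-protocol for $\mathrm{GHD}_n$ satisfies
$$(w+1)^2s=\Omega(n/\log^2n).$$

**Proof.** Draw the public string, a uniformly random threshold $\tau\in(0,1]$, and $K(w+1)$ independent settings of the private coins, where $K$ is a large absolute constant.

For a proof $z$, let $p_z(x,y)$ be the fraction of these settings under which Bob accepts. Fix an input. By Hoeffding's inequality and a union bound, with probability at least $0.99$ all $2^w$ fractions are within $0.01$ of their expectations.

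Over $\mathbb C$, let $M(x,y)$ be the number of proofs $z$ with $p_z(x,y)\ge\tau$. Then
$$\Pr[M(x,y)\ne0]=\mathbb E\big[\max_zp_z(x,y)\big],$$
which is within $0.02$ of the value of $(x,y)$.

The number $p_z(x,y)$ is determined by $y$ and Alice's $K(w+1)$ messages for the proof $z$. Hence $M$ has a $(2^w,K(w+1)s)$-factorization.

If $\varphi\sqrt s>1/4$, the theorem already holds. Otherwise, apply Lemma 8 with $\lambda=\varphi\sqrt s$ to get
$$1/8\le(8K+14)(w+1)\varphi\sqrt s,$$
which is the claimed bound. $\square$

The trade-off is optimal up to logarithmic factors at both ends. With $w=0$, Alice can send her whole input. With $s=1$, the Arthur–Merlin protocol of Theorem 9 has $w=O(\sqrt n)$.

In the streaming model of Gur and Raz [GR15], a one-pass algorithm has private coins, a public random string, and a $w$-bit proof that may depend on that string and on the stream. We let $s$ be the number of bits in its configuration. With an honest proof it must give a correct answer with probability at least $2/3$. Under any proof strategy it may give a wrong answer with probability at most $1/3$.

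**Corollary 12.** For small $\varepsilon>0$, any such algorithm that approximates the number of distinct elements within a factor $1\pm\varepsilon$, on streams and universes of size $\Theta(\varepsilon^{-2})$, satisfies
$$(w+1)^2s=\Omega\left(\frac1{\varepsilon^2\log^2(1/\varepsilon)}\right).$$
In particular, $w+s=\tilde\Omega(\varepsilon^{-2/3})$.

**Proof.** We use the reduction of [IW03] with $n=\lfloor1/(4\varepsilon^2)\rfloor$. Alice streams the pairs $(i,x_i)$ and sends the configuration to Bob, who streams the pairs $(i,y_i)$.

The stream has $n+\operatorname{dist}(x,y)$ distinct elements. A correct estimate is therefore below $3n/2$ on $1$-inputs and above $3n/2$ on $0$-inputs. Bob accepts if the algorithm returns an estimate below $3n/2$. This is a $(w,s)$-protocol for $\mathrm{GHD}_n$, and Theorem 11 applies. $\square$
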